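\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\mathrm{dist}}
\newcommand\vol{\mathrm{vol}}
\newcommand\Det{\mathop{\mathrm{Det}}}
\newcommand\co{\mathop{\mathrm{co}}}
\newcommand\osc{\mathop{\mathrm{osc}}}
\newcommand\avg{\mathop{\mathrm{avg}}\nolimits}
\newcommand\cJ{\mathcal J}
\newcommand\cG{\mathcal G}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large Rigidity of $C^{1,\alpha}$ isometric immersions of surfaces\\ below Borisov's exponent}\\[5mm]
\begin{minipage}{0.85\textwidth}\small
\begin{center}{\bf Abstract}\end{center}
We show that $2/3$ is not the threshold for the rigidity of $C^{1,\alpha}$ isometric immersions of surfaces in $\R^3$. There is a universal $\alpha_0<2/3$ such that for $\alpha>\alpha_0$ the Gauss curvature determines the degree of the normal map. In this range closed surfaces of positive curvature are convex and unique up to congruence, and flat surfaces are developable. This improves the theorem of Borisov from 1958--59 and the later results at the exponent $2/3$.

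The obstruction to rigidity is a flux which measures the failure of the chain rule for the Hessian determinant. The proof uses an anisotropic blow-up at a place where this flux is extremal, a hypoelliptic equation for the distribution of one partial derivative, and a Caccioppoli estimate for the other.
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Main result}
Orientation preserving isometric maps between manifolds of the same dimension are rigid as soon as they are Lipschitz. This rigidity is stable, in Euclidean space \cite{FJM} and on manifolds \cite{KMS}. Conti, Dolzmann and M\"uller \cite{CDM} obtained the optimal estimate for self-maps of a compact manifold. These results rest on the divergence structure of the Jacobian. For a surface in $\R^3$ the relevant Jacobian is that of the normal, and rigidity depends on the regularity of the map. By Nash and Kuiper \cite{Nash,Kuiper} it fails completely in $C^1$. In the positive direction one has the following classical result.

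\begin{theorem}[Borisov \cite{Borisov}, see also \cite{CDS}]\label{th:borisov}
Let $M$ be a closed oriented surface with a $C^2$ metric of positive Gauss curvature, and let $\alpha>2/3$. Then the image of every $C^{1,\alpha}$ isometric immersion of $M$ in $\R^3$ bounds a convex body, and any two such images are congruent.
\end{theorem}

To locate the exponent at which flexibility turns into rigidity is a well-known problem, see \cite{Gromov}. The flexible range has been enlarged repeatedly. For two-dimensional domains it was shown to contain $\alpha<1/7$ in \cite{CDS}, $\alpha<1/5$ in \cite{DIS}, and $\alpha<1/3$ in \cite{CHI}; see \cite{Inauen} for a recent account.

On the rigid side, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} gave a short proof of Theorem~\ref{th:borisov} by a commutator estimate. Lewicka and Pakzad \cite{LP} treated the Monge--Amp\`ere equation. De Lellis and Pakzad \cite{DP} and Pakzad \cite{Pakzad} reached the little H\"older space $c^{1,2/3}$. For fractional Sobolev spaces see \cite{LPS,NN}. In the H\"older scale all these arguments stop at $2/3$, where a cubic error term ceases to vanish.

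Here we show that rigidity persists below this exponent.

\begin{theorem}\label{th:main}
There is a number $\alpha_0<2/3$ with the following property. Let $(M,g)$ be an oriented surface with a $C^2$ metric and Gauss curvature $K$. Let $\alpha>\alpha_0$, and let $u\in C^{1,\alpha}_{\rm loc}(M;\R^3)$ be an isometric immersion with normal $N$.
\begin{enumerate}
\item For every open $V\subset\subset M$ and every $\phi\in C_c^\infty(S^2\setminus N(\partial V))$,
\[
\int_V\phi(N)\,K\,d\vol_M=\int_{S^2}\phi(e)\deg(N,V,e)\,d\vol_{S^2}(e).
\]
\item If $K\ge0$, then $|N(A)|\le\int_AK\,d\vol_M$ for every Borel set $A\subset M$.
\item If $M$ is closed and connected and $K>0$, then $u$ is an embedding onto the boundary of a convex body. It is unique up to an isometry of $\R^3$.
\item If $K=0$, then $u$ is developable: every point has a neighbourhood on which $N$ is constant, or lies in the interior of a geodesic segment on which $N$ is constant and which $u$ maps to a straight segment.
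\end{enumerate}
\end{theorem}

By (ii), for $K\geq 0$ the surface has locally bounded extrinsic curvature in the sense of Pogorelov \cite{Pogorelov}. By (iii), the Nash--Kuiper theorem fails in $C^{1,\alpha}$ for $\alpha>\alpha_0$. The number $\alpha_0$ comes from a compactness argument. We do not compute it, and the exact threshold remains open.

Theorem~\ref{th:main} follows from a chain rule for the Hessian determinant. For $v\in C^{1,\alpha}$ with $\alpha>1/2$, mollifications $v_r$ and smooth $\phi$, the functions $\phi(\nabla v_r)\det D^2v_r$ converge to a distribution $\cJ_\phi$. We write $\Det D^2v:=\cJ_1$.

\begin{theorem}\label{th:chain}
There is $\alpha_0<2/3$ with the following property. Let $\alpha\in(\alpha_0,2/3)$ and $\Omega\subset\R^2$ be open. If $v\in C^{1,\alpha}_{\rm loc}(\Omega)$ and $\Det D^2v\in C^{3\alpha-2}_{\rm loc}(\Omega)$, then
\[
\cJ_\phi=\phi(\nabla v)\Det D^2v\qquad\text{for all }\phi\in C^\infty(\R^2).
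\]
\end{theorem}

It is essential that $\nabla v$ is a gradient. For every $\alpha<2/3$ the construction of Wenger and Young \cite{WY} gives planar $C^\alpha$ maps with vanishing distributional Jacobian and nonzero degree. Thus no argument based only on the H\"older regularity of $N$ and on its Jacobian can prove Theorem~\ref{th:main}.

\subsection{Strategy of proof}
The defect in the chain rule is $\nabla\phi(\nabla v)\cdot\Pi$, where $\Pi$ is a distribution of order $3\alpha-2$. It is analogous to the energy flux of an Euler flow \cite{CET,DR}. We use coordinates $(t,y)$, put $f=\partial_yv$, and suppose that the second component of $\Pi$ does not vanish. The proof has three steps.
\begin{enumerate}
\item Selection of an extremal cell: \quad Since $3\alpha-2$ is small, there is a region in which the flux is almost constant over many scales. The flux may be arbitrarily small compared with the H\"older norm, so an isotropic blow-up would lose it. We use instead \emph{cells}, which are components of the sets $\{t\in I,\ f\in J\}$, and we rescale $t$, $y$ and $f$ independently. After this no bound on the H\"older norm is left.
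\item Monotonicity and smoothness: \quad Because $\nabla v$ is a gradient, the distribution $m(t,c)$ of the values of $f$ in a cell satisfies $m_{tt}=\varpi m_{ccc}$ in the limit, with a constant $\varpi\neq0$. Hence $m$ is smooth, and analytic in $c$. This excludes local maxima of $f$, and $f$ converges to a smooth function which is increasing in $y$.
\item Compactness of $\partial_tv$: \quad We control $\partial_tv$ along a nested sequence of steep transitions of $f$ and spread this control by a Harnack inequality. Then $v$ converges strongly in $W^{1,2}$ to a smooth function with $\det D^2v=0$. Such a function carries no flux, which contradicts $\varpi\ne0$.
\end{enumerate}
A loose analogue of the result is the theorem of Dafermos \cite{Dafermos} that continuous solutions of scalar conservation laws produce no entropy. There, too, the conclusion goes beyond what commutator estimates give.

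\section{Preliminaries and notation}
Until the end of Section~\ref{se:blowup} we assume
\[
3/5<\alpha<2/3,\qquad \sigma:=2-3\alpha .
\]
We fix an open disc $B\subset\R^2$, and we extend functions to $\R^2$ with finite H\"older norm. An \emph{$r$-bump} is a smooth function supported in a disc of radius $r\le1$ with $|\nabla^k\varphi|\le r^{-k}$ for $k\le2$. We write $S\in C^{-s}$ if $|S[\varphi]|\le Cr^{2-s}$ for all $r$-bumps supported in a neighbourhood of $\overline B$.

\begin{lemma}\label{le:dual}
Let $0<s<\alpha$ and $S\in C^{-s}$. If $\xi$ is supported in $\overline B$, $|\xi|\le1$ and $[\xi]_\alpha\le\rho^{-\alpha}$ with $\rho\le1$, then
\[
|S[\xi]|\le C\rho^{-s}\int|\xi|^{1-s/\alpha}\,dx .
\]
\end{lemma}
\begin{proof}
Locally $C^{-s}=B^{-s}_{\infty,\infty}$ is the dual of $W^{s,1}$. We have $\|\xi(\cdot+z)-\xi\|_{L^1}\le2\int\min(|\xi|,|z/\rho|^\alpha)\,dx$. Now integrate against $|z|^{-2-s}dz$.
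\end{proof}
Likewise $S[\xi]$ is continuous under uniform convergence with bounded $C^\alpha$ norm. This justifies the approximations of test functions below.

\subsection{The flux}
Let $w\in C^\alpha(\R^2;\R^2)$, $\phi\in C^\infty(\R^2)$ and $\partial_1\Phi=\phi$. Since $dw_2\in C^{\alpha-1}$, we can define
\begin{equation}\label{eq:J}
\cJ_\phi[\xi]:=-\int\Phi(w)\,d\xi\wedge dw_2=\lim_{k\to\infty}\int\xi\,\phi(w_k)\det\nabla w_k\,dx .
\end{equation}
Here $\xi\in C^{1,\alpha}_c$, and $w_k$ are any $C^1$ maps which converge to $w$ in $C^\beta$ for some $\beta>1/2$. In particular $\cJ_\phi$ is invariant under $C^{1,\alpha}$ changes of coordinates. We put $E:=\cJ_1$.

\begin{lemma}\label{le:flux}
Suppose that $\cJ_{\phi_0}\in C^{-\sigma}$ for some $\phi_0>0$. Then $E$ and $\Pi_i:=\cJ_{p_i}-w_iE$ belong to $C^{-\sigma}$, and for every $\phi$
\begin{equation}\label{eq:taylor}
\cJ_\phi=\phi(w)E+\partial_1\phi(w)\,\Pi_1+\partial_2\phi(w)\,\Pi_2 .
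\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi$ be an $r$-bump centred at $x$. If $\phi$ vanishes to order $n$ at $w(x)$, choose $\Phi$ vanishing to order $n+1$ there. Lemma~\ref{le:dual} then gives $|\cJ_\phi[\varphi]|\le Cr^{(n+2)\alpha}$. Applied to $\phi_0-\phi_0(w(x))$, this shows that $E\in C^{-\sigma}$. Next, $\Pi_i[\varphi]=\cJ_{p_i-w_i(x)}[\varphi]+O(r^{4\alpha})$, so $\Pi_i\in C^{-\sigma}$. By Taylor's formula the two sides of \eqref{eq:taylor} differ on $\varphi$ by $O(r^{4\alpha})$. Since $4\alpha>2$, a partition of unity shows that they agree.
\end{proof}

From now on
\[
x=(t,y),\qquad w=\nabla v=(q,f),\qquad E\in C^{-\sigma},\qquad \Pi:=\Pi_2 .
\]
We call $t$ time, and the words left and right refer to $y$. To prove Theorem~\ref{th:chain} it suffices to show that $\Pi=0$ in $B$, because the coordinates can be exchanged.

\begin{lemma}\label{le:identity}
For smooth $\Psi$ and $\xi\in C_c^\infty(B)$,
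\begin{equation}\label{eq:master}
\Pi[\xi\Psi'''(f)]+E[\xi\Psi''(f)]=\int\big(\xi_{ty}\Psi'(f)q-\xi_{tt}\Psi(f)\big)dx+\tfrac12(\partial_yq^2)[\xi_y\Psi''(f)] .
\end{equation}
If $\Psi'''(f)=0$ near the support of $\xi_y$, the last term equals $-\frac12\int\xi_{yy}\Psi''(f)q^2dx$.
\end{lemma}
\begin{proof}
For smooth $v$ we have $\Psi''(f)\det D^2v=\partial_t(q\,\partial_y\Psi'(f))-\partial_y(q\,\partial_t\Psi'(f))$. Integrate by parts and use $q_y=f_t$. Then pass to the limit by \eqref{eq:taylor}.
\end{proof}
The identity is local. We may therefore use different functions $\Psi$ on different open sets, provided that on the overlaps they agree near the values of $f$. Where $\Psi$ is affine the identity is trivial, also outside $B$. For quadratic $\Psi$ it reads
\begin{equation}\label{eq:quadratic}
E[\xi]=\int\big(\xi_{ty}(f-c)q-\tfrac12\xi_{tt}(f-c)^2-\tfrac12\xi_{yy}q^2\big)dx .
\end{equation}

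\subsection{Cells and fronts}
A \emph{box} is a product $W=I\times J$ of open intervals in the $(t,c)$ plane. We denote their half-lengths by $T$ and $h$, and concentric dilations by $\lambda I$ and $\lambda J$. Put $F(t,y):=(t,f(t,y))$.

A \emph{cell} over $W$ is a component of $F^{-1}(W)$ with closure in $B$. A \emph{piece} over $W$ is a union of such cells with closure in $B$. For a set $U$ we write $U_t$ for its slice at time $t$. The \emph{hull} $\co U$ is the set whose slices are the convex hulls of the $U_t$.

A \emph{profile} over $W$ is a continuous function $\tilde f:I\times\R\to\overline J$ whose \emph{transition set} $\{\tilde f\in J\}$ is a piece over $W$ on which $\tilde f=f$. It is \emph{crossing} if its values at $y=\pm\infty$ differ.

\begin{lemma}\label{le:top}
\begin{enumerate}
\item Every cell $U$ is the transition set of a unique profile $f_U$. We call $U$ a \emph{front} if $f_U$ is crossing.
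\item The transition set of a crossing profile over $W$ contains a front over each box $W'\subset W$.
\item Let $U$ be a cell and $x=(t_1,y)\in\co U\setminus U$. Then an arc in $U$ and a segment of $\{t=t_1\}$ with $x$ in its interior bound a Jordan domain. This domain lies in $\co U$, on one side of $\{t=t_1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The slab $I\times\R$ is simply connected and $U$ is connected. Hence each component of the complement of $U$ in the slab has connected boundary. On this boundary $f$ equals one endpoint of $J$, and we extend it by this constant.

(ii) At a fixed time count the passages of the profile through $J'$, with signs. The sum is $\pm1$, so some cell has a nonzero count.

(iii) Join two points of $U_{t_1}$ on opposite sides of $x$ by a simple path in $U$. Take a subarc between consecutive visits to the two half-lines.
\end{proof}

A \emph{barrier} for $I$ is a simple curve in $\overline I\times\R$ which joins the two boundary lines and meets them only at its ends. It has a left and a right side. A front over $I\times J$ contains a barrier for every $I'\subset\subset I$. Suppose that a profile is below an interval $J'$ on one barrier and above $J'$ on another. Truncating it to $\overline{J'}$ between the barriers and extending by constants gives a crossing profile. So there is a front with levels $J'$ between the barriers.

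Finally let $\zeta_W(t,c):=(1-|t-t_0|/T)_+(1-|c-c_0|/h)_+$, where $(t_0,c_0)$ is the centre of $W$. For a cell $U$ over $W$ put $\zeta_U:=\zeta_W(F)1_U$. Bilinear interpolation on a grid of mesh $(T/n_1,h/n_2)$ gives
\begin{equation}\label{eq:refine}
\zeta_U=\sum_{U'}c_{U'}\zeta_{U'} .
\end{equation}
The sum runs over the cells $U'\subset U$ over the grid boxes of half-lengths $T/n_1$, $h/n_2$, and $c_{U'}$ is the value of $\zeta_W$ at the centre of the box.

We call $\zeta$ \emph{normalized} on $W$ if it vanishes on $\partial W$, $|\partial_t\zeta|\le1/T$ and $|\partial_c\zeta|\le1/h$. By dyadic interpolation such a function is a sum over $l\geq0$ of functions $\zeta_{W'}$, with grid boxes $W'\subset W$ of relative size $2^{-l}$ and coefficients at most $C2^{-l}$.

\section{Cells detect the flux}
The functions $\zeta_U$ do not resolve long intervals on which $f$ is almost constant. We first show that no flux is hidden there.

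\begin{proposition}\label{pr:detect}
Let $\sigma<1/200$. If $\Pi[\zeta_U]=0$ for all cells $U$, then $\Pi=0$ in $B$.
\end{proposition}
\begin{proof}
Fix $\xi\in C_c^\infty(B)$. Constants may depend on $v$ and $\xi$. Let $h\to0$, $\ell:=h^{1/100}$ and $T:=h^{6/5}$. Let $\varphi(t)$ belong to a smooth partition of unity at scale $T$, with support in an interval $I$ of length $2T$. It suffices to show that $\Pi[\varphi\xi]=o(T)$.

Suppose that at some time $t_0\in I$ we have $|f-c|\le2h$ on a segment of length $\ell$ near the support of $\xi$. Let $\chi(y)$ be the square of a cutoff function on this segment, and put $M(t):=\int\chi(f-c)^2dy$. Test \eqref{eq:quadratic} with $(s-|t-t_0|)_+\chi(y)$ for $s\le2T$. This yields
\[
\sup M\le2M(t_0)+CT\ell^{-1/2}\sup M^{1/2}+CT^{2-\sigma}/\ell ,
\]
where the suprema are over $|t-t_0|\le2T$. Hence $M\le C\ell h^2$. So at every time in $I$ we have $|f-c|\le C_1h$ on a subset of the segment of measure at least $\ell/10$.

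Let $h_1:=C_2h/\ell$ with $C_2$ large. By averaging there is a translate $L$ of $h_1\mathbb Z$ such that
\begin{equation}\label{eq:comb}
|\{x\in B:\ t\in I,\ \dist(f,L)\le C_1h\}|<\ell T/10 .
\end{equation}
Then there is no segment as above with $c\in L$. Let $\vartheta\geq0$ be $h_1$-periodic with mean $1$, supported within distance $h$ of $L$, with $\vartheta+h|\vartheta'|\le C/\ell$. Let $\Psi$ be periodic with $\Psi'''=1-\vartheta$. We use \eqref{eq:master}, and Lemma~\ref{le:dual} for $E$ and for $\partial_yq^2\in C^{\alpha-1}$. The result is
\[
|\Pi[\varphi\xi(1-\vartheta(f))]|\le CT\big(h_1^3T^{-2}+h_1^2T^{-1}+h_1h^{-2/3}\big)=o(T).
\]

To estimate $\Pi[\varphi\xi\vartheta(f)]$, subdivide time further at scale $h^2$. On this scale $f$ changes by $o(h)$. Hence a component of $\{|f-c|<h\}$, $c\in L$, over such a time interval which meets the support of $\xi$ has diameter at most $C\ell$. So it is a cell. By assumption $\Pi$ vanishes on it against all normalized functions of $F$. We may therefore subtract a constant from $\xi$ on each cell, which gains a factor $\ell$. Lemma~\ref{le:dual} and \eqref{eq:comb} now give $|\Pi[\varphi\xi\vartheta(f)]|\le Ch^{-2\sigma}\ell T=o(T)$.
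\end{proof}

\section{Selection of an extremal cell}\label{se:select}
We put $\theta:=40\sigma$ and $Q:=(-1,1)^2$. From here on, constants are universal unless we indicate otherwise.

\begin{proposition}\label{pr:select}
Let $\sigma$ be small and $\Pi\ne0$ in $B$. After affine changes of $t$ and of $y$, multiplication of $v$ by a constant and addition of an affine function, the following holds. There are a cell $U$ over $Q$ with $|U|=1$ and $\int\zeta_U\ge1/512$, and a number $\varpi\in[1/16,8]$, with these properties.
\begin{enumerate}
\item If $Y$ is a piece over any box with $T,h\le1$, if $|Y|\le1/\sigma$, and if $\zeta$ is normalized, then
\begin{equation}\label{eq:H1}
|\Pi[\zeta(F)1_Y]|\le C(Th)^{-\theta}|Y| .
\end{equation}
\item If $\xi$ is supported in $B$, $|\xi|\le1$ and $|\xi(x)-\xi(x')|\le\rho^{-1}(|x-x'|+\osc_{[x,x']}f)$ with $\rho\le1$, then
\begin{equation}\label{eq:H2}
|E[\xi]|\le\sigma\rho^{-\theta}|\{\xi\ne0\}| .
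\end{equation}
This remains true after a shear $y\mapsto y-\gamma(t)$, if $\gamma$ is affine and its graph meets $B$ at two times at least $\sigma$ apart.
\item For the decomposition \eqref{eq:refine} with $n_1=n^3$, $n_2=n^2$, and for $e^{-1/\sigma}\le\lambda<1$,
\begin{equation}\label{eq:H3}
\sum c_{U'}\Big|\Pi[\zeta_{U'}]-\varpi\int\zeta_{U'}\Big|\le C_n\sigma,\qquad
\sum_{|U'|\le\lambda}c_{U'}\int\zeta_{U'}\le\frac{C_n}{|\log\lambda|}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1}: The extremal problem.\\
For $A>0$ and a cell $U$ put $\mu:=\int\zeta_U$, $z:=\mu/|U|$ and
\[
\kappa:=\frac{h^3}{T^2},\qquad \omega:=A|U|^\sigma T^{-3\sigma},\qquad
\Lambda(\omega,\kappa):=\omega\max\Big(\frac\omega\kappa,\frac\kappa\omega\Big)^{10\sigma}.
\]
The function $\Lambda$ is increasing in $\omega$. We claim that for large $A$ all cells with $T,h\le1$ satisfy
\begin{equation}\label{eq:major}
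|\Pi[\zeta_U]|\le\mu z^{-10\sigma}\Lambda(\omega,\kappa).
\end{equation}
Let $\rho:=\min(T,h^{1/\alpha})$. With constants depending on $v$, Lemma~\ref{le:dual} gives $|\Pi[\zeta_U]|\le C\mu z^{-2\sigma}\rho^{-\sigma}$, and H\"older continuity gives $|U|\ge c\rho^2z^4$. Thus $\omega\ge cAz^{4\sigma}(\rho/T)^{3\sigma}\rho^{-\sigma}$. If $\rho=T$, use $\Lambda\ge\omega$. Otherwise $\kappa=(\rho/T)^2\rho^{-\sigma}$, and we use $\Lambda\ge\omega^{1+10\sigma}\kappa^{-10\sigma}$. In both cases $\Lambda\ge cAz^{5\sigma}\rho^{-\sigma}$ for large $A$, which proves the claim.

Let $h_0$ be small, depending on $v$ and $\sigma$. Let $A$ be the least constant for which \eqref{eq:major} holds for all cells with $T,h\le h_0$. By Proposition~\ref{pr:detect} some cell has nonzero flux. Refining it by \eqref{eq:refine} to boxes with $T,h\in[h_0/2,h_0]$ shows that $A\ge ch_0^{20\sigma}$, with $c$ depending on $v$. We choose a cell $U$ with $T,h\le h_0$ and
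\[
|\Pi[\zeta_U]|\ge(1-\sigma)\mu z^{-10\sigma}\Lambda(\omega,\kappa).
\]

{\it Step 2}: The shape of $U$.\\
Primes denote the quantities of the cells $U'$ in \eqref{eq:refine}. Since $\sum c_{U'}\mu'=\mu$, \eqref{eq:major} and H\"older's inequality imply
\begin{equation}\label{eq:holder}
1-\sigma\le\Big(\sum c_{U'}\frac{|U'|}{|U|}\Big)^{10\sigma}\sup_{U'}\frac{\Lambda(\omega',\kappa')}{\Lambda(\omega,\kappa)} .
\end{equation}
If $\kappa\ge8\omega$, take $(n_1,n_2)=(1,2)$. The right hand side is then at most $2^{10\sigma}8^{-10\sigma}$. If $\omega\ge4\kappa$, take $(n_1,n_2)=(2,1)$, and it is at most $2^{10\sigma}2^{4\sigma}4^{-10\sigma}$. Both are impossible, so $1/8\le\omega/\kappa\le4$.

For $(n_1,n_2)=(n^3,n^2)$ we have $\kappa'=\kappa$ and
\begin{equation}\label{eq:ratio}
\Lambda(\omega',\kappa')\le n^{10\sigma}(|U'|/|U|)^{\sigma/2}\Lambda(\omega,\kappa).
\end{equation}
Moreover $\sum c_{U'}|U'|\le4(z+2n^{-2})|U|$. So \eqref{eq:holder} with $n=32$ gives $z\ge1/512$.

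{\it Step 3}: The flux is almost constant.\\
Put $P:=\Pi[\zeta_U]/\mu$. Then $\omega/2\le|P|\le2\omega$. We have $\mu'z'^{-10\sigma}\le\mu'+10\sigma|U'|$. Hence \eqref{eq:major} and \eqref{eq:ratio} give
\[
\Pi[\zeta_{U'}]/P\le(|U'|/|U|)^{\sigma/2}\mu'+C_n\sigma|U'| .
\]
The sums of $c_{U'}\Pi[\zeta_{U'}]/P$ and of $c_{U'}\mu'$ are equal. Therefore
\[
\sum c_{U'}\big|\Pi[\zeta_{U'}]/P-\mu'\big|+\sum c_{U'}\mu'\big(1-(|U'|/|U|)^{\sigma/2}\big)\le C_n\sigma|U| .
\]

{\it Step 4}: Rescaling.\\
Let $a:=|U|/T$, and let $(t_0,c_0)$ be the centre of the box. We use the variables $(t-t_0)/T$, $y/a$ and the function $\pm(v-c_0y)/(ha)$. This multiplies $\Pi$ by $\pm1/\kappa$ and $E$ by $h/\kappa$. We choose the sign so that $\varpi:=\pm P/\kappa>0$. Step 3 gives (iii).

For a cell of area at most $1/\sigma$ over a box of rescaled half-lengths $T',h'\le1$, \eqref{eq:major} gives \eqref{eq:H1} for $\zeta=\zeta_{W'}$. The dyadic expansion of a normalized function gives (i).

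In the original variables $\kappa\le C|P|\le C\rho^{-\sigma}$. For small $h_0$ this forces $T\ge h^2$, and then $\rho\ge h^2$, $a\ge ch^4$ and $\kappa\ge c\,\omega\ge ch^{24\sigma}$. The change of variables, including an admissible shear, thus has Lipschitz constant at most $h^{-10}$, while $h/\kappa\le h^{1/2}$. So (ii) follows from Lemma~\ref{le:dual} if $h_0$ is small.
\end{proof}

\section{The geometry of cells}\label{se:geom}
In this section and the next we assume only \eqref{eq:H1} and \eqref{eq:H2}, with $\sigma$ small. All pieces have area at most $1/\sigma$. With a large universal constant $C_0$ we put
\[
\delta(T,h):=C_0T^2h^{-3}(Th)^{-\theta}.
\]

\subsection{Three almost affine functions of time}
Let $\tilde f$ be a profile over $I\times J$ with transition set $Y$. Let $\Psi''\in C_c^\infty(J)$, with $\Psi=0$ below $J$ and $\Psi(c)=a_0+a_1c$ above $J$. We assume that $a_0=a_1=0$, or that $\tilde f$ passes from $\inf J$ at $y=-\infty$ to $\sup J$ at $y=+\infty$. The opposite orientation reduces to this one by the substitution $v\mapsto-v(t,-y)$, which preserves $\Pi$ and $E$.

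Let $\Psi^\sharp$ be $\Psi(f)$ on $Y$, zero where $\tilde f=\inf J$, and $a_0+a_1f$ where $\tilde f=\sup J$. For a fixed $y_+$ to the right of $Y$ put $\mathcal M(t):=\int_{-\infty}^{y_+}\Psi^\sharp dy-a_1v(t,y_+)$. By \eqref{eq:master},
\begin{equation}\label{eq:B}
\int\varphi''\mathcal M\,dt=-\Pi[\varphi\Psi'''(f)1_Y]-E[\varphi\Psi''(f)1_Y]\qquad\text{for }\varphi\in C_c^\infty(I).
\end{equation}
We take for $\Psi$ fixed shapes rescaled to $J$, so that $|\Psi^{(k)}|\le Ch^{-k}$ for $2\le k\le4$, and for $\varphi$ tent functions. By \eqref{eq:H1} and \eqref{eq:H2},
\begin{equation}\label{eq:affine}
\mathcal M\text{ is within }\delta(T,h)|Y|/T\text{ of an affine function on }I .
\end{equation}
On short subintervals the same estimate gives a modulus of continuity for $\mathcal M$. We use three cases.
\begin{enumerate}
\item If $\Psi\in C_c^\infty(J)$, then $\mathcal M(t)=\int_{Y_t}\Psi(f)\,dy$.
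\item If $\Psi=\Theta$ is a \emph{step}, that is, increases from $0$ to $1$, then $y_+-\mathcal M$ equals
\[
\Gamma_\Theta(t):=\int_\R\big(1_{y>0}-\Theta(\tilde f)\big)dy\in\co Y_t .
\]
\item Let $c_0$ be the centre of $J$, and let $\Psi=(c-c_0)/h$ above $J$. If $\delta(T,h)\le1$ and $Y\subset\{|y-\gamma(t)|<b\}$, we obtain an affine function $L(t)$ with
\begin{equation}\label{eq:height}
|v-c_0y-L(t)|\le C\int_{\gamma(t)-b}^{\gamma(t)+b}(h+|f-c_0|)\,dy'\qquad\text{for }|y-\gamma(t)|\le b .
\end{equation}
\end{enumerate}

\subsection{Leaves}
Let $\tilde f$ be a profile on $I\times\R$, or $f$ itself. Let $t_1\in I$, and let $J_0$ be an open interval or half-line. A \emph{leaf} is a component of $\{\tilde f\in J_0,\,t>t_1\}$ or of $\{\tilde f\in J_0,\,t<t_1\}$ with compact closure in $I\times\R$. For a union $D$ of leaves, let $D_*$ be the set of $y$ such that $\tilde f(t_1,y)\in J_0$ and one of the two components adjacent to $(t_1,y)$ belongs to $D$.

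\begin{lemma}\label{le:leaf}
Let $T,h'\le1$ and $D':=D\cap\{\dist(\tilde f,\partial J_0)<h'\}$. Suppose that $D'$ lies in the transition set or, if $\tilde f=f$, in a compact subset of $B$. Then
\[
\big|\{y\in D_*:\ \dist(\tilde f(t_1,y),\partial J_0)\ge h'\}\big|\le\delta(T,h')|D'|/T .
\]
If $\tilde f$ is a profile and $(t_1,y)\in\{\tilde f\in J_0\}$ is adjacent to no leaf, then for every $I'\subset\subset I$ containing $t_1$ there is a barrier in $\{\tilde f\in J_0\}$ which meets $\{t=t_1\}$ only in this point.
\end{lemma}
\begin{proof}
Consider the leaves in $\{t>t_1\}$; the others are treated in the same way. Let $\Psi\ge0$ vanish outside $J_0$ and near $\partial J_0$, and equal $1$ at distance at least $h'$ from $\partial J_0$. Use \eqref{eq:master} with $\xi=(t-t_1)_+$, with $\Psi(\tilde f)$ on $D$, and with zero elsewhere. No cutoff at later times is needed, because the leaves end. We get
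\begin{equation}\label{eq:leaf}
\int_{D_*}\Psi(\tilde f)\,dy\le-\Pi[\xi\Psi'''(\tilde f)1_D]-E[\xi\Psi''(\tilde f)1_D] .
\end{equation}
The set $D'$ consists of at most two pieces over boxes with time interval $(t_1,\sup I)$. Since the leaves end, these are also pieces over longer boxes. So \eqref{eq:H1} and \eqref{eq:H2} apply.

A profile is constant for large $|y|$ on either side. Hence a component which is not a leaf contains points of all later, respectively earlier, times in $I$. This gives the barrier.
\end{proof}

\begin{lemma}\label{le:tube}
\begin{enumerate}
\item Let $Z'\subset Z$ be cells over $I\times\frac13J$ and $I\times J$. Let $t_1\in\frac12I$ and $\beta:=|Z_{t_1}|+\delta(T,h)|Z|/T$. Then $|\co Z'_t|\le C\beta$ for all $t\in I$. If $Z'$ is a front, then $Z'\subset\{|y-\gamma(t)|<C\beta\}$ for an affine function $\gamma$.
\item Let $Z$ be a cell over $I\times J$, and let $c$ be the centre of $J$. Assume that $\delta(T,h)\le1/4$ and $|\co Z_t|\le\beta\le1/(2\sigma)$ for all $t$. Then $|\{y\in\co Z_t:|f-c|>(k+1)h\}|\le2^{1-k}\beta$ for all $t$ and $k\ge0$.
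\end{enumerate}
\end{lemma}
\begin{proof}
(i) Apply \eqref{eq:affine} to $Z$, with $0\le\Psi\le1$ compactly supported and equal to $1$ on $\frac23J$. Since $\mathcal M\ge0$ and $t_1\in\frac12I$, we get $\mathcal M\le C\beta$ on $I$. By Lemma~\ref{le:top}(iii), the points of $\co Z'_t$ with $f_Z\notin\frac23J$ are adjacent to leaves of $f_Z$ for one of the two half-lines outside $\frac13J$. By Lemma~\ref{le:leaf} they have measure at most $C\beta$. If $Z'$ is a front, apply \eqref{eq:affine} to $\Gamma_\Theta$ for the profile $f_{Z'}$.

(ii) Let $A_k:=\sup_t|\{y\in\co Z_t:f>c+kh\}|$ for $k\ge1$. These points are adjacent to leaves of $\{f>c+kh\}$ which lie in $\co Z$. So Lemma~\ref{le:leaf} gives $A_{k+1}\le2\delta A_k\le A_k/2$. Low values are treated likewise.
\end{proof}

\section{A Caccioppoli estimate for the time derivative}\label{se:cacc}
We now estimate $q=\partial_tv$ near a front, with constants independent of the H\"older norm. Let $\eps:=10^{-3}$, and assume that $\theta\le\eps/10$.

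\begin{definition}
A \emph{tube of width $b$} consists of a front $Z$ over a box $I\times J$ and an affine function $\gamma(t)$ with slope $s$, subject to the following conditions. We have $Z\subset\{|y-\gamma|<b\}$ and $P:=\{t\in\frac12I,\,|y-\gamma|<20b\}\subset\subset B$. With $c$ the centre of $J$,
\begin{gather*}
b^{1+\eps}\le h\le1,\qquad h^{3/2}b^{3\eps}\le T\le h^{3/2}b^{\eps},\\
|s|\le b^{-0.52},\qquad \|f-c\|_{L^{100}(P)}\le hb^{-\eps}.
\end{gather*}
Its \emph{excess} is
\[
\cG:=\min_{\bar q\in\R}\ \avg_{\{t\in\frac14I,\ |y-\gamma|<b\}}\big(q+s(f-c)-\bar q\big)^2 .
\]
\end{definition}

\begin{proposition}\label{pr:cacc}
There are universal constants $b_*,C>0$ such that every tube of width $b\le b_*$ satisfies $\cG\le Cb^{0.9}$.
\end{proposition}

The proof is by recursion on narrower tubes. In all estimates $b_*$ is small enough that positive powers of $b$ absorb constants.

\begin{lemma}\label{le:child}
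Consider a tube of width $b\le b_*$, and put $b':=b^{1+\eps}$ and $T':=h^{3/2}b'^{\,3\eps}$. Over every interval $I'\subset\frac12I$ of half-length $T'$ there is a tube $(Z',\gamma')$ of width $b'$ with $Z'\subset Z$.
\end{lemma}
\begin{proof}
Let $C_1$ be a large constant, $\beta:=b'/C_1$, $L:=105C_1$ and $\lambda_0:=h\beta/(100b)$. Call $\lambda=2^i\lambda_0\le h/(10L)$, $i\geq0$, \emph{admissible} if the following exist:
\begin{itemize}
\item an interval $J'$ of half-length $\lambda$, whose centre $c'$ satisfies $|c'-c|\le h/8+L\lambda$;
\item a front in $Z$ over $I'\times J'$, whose slice at some time in $\frac12I'$ has measure at most $\beta$.
\end{itemize}
Since $|Z_t|\le2b$, Lemma~\ref{le:top}(ii) and the pigeonhole principle show that $\lambda_0$ is admissible. We take the largest admissible $\lambda$.

We have $\delta(T',\lambda)\le Cb^{2\eps}$, so $b\,\delta(T',\lambda)\le\beta$. By Lemma~\ref{le:tube}(i) there is a front $Z'$ over $I'\times\frac13J'$ in a strip $\{|y-\gamma'|<b'\}$, if $C_1$ is large. Put $h':=\lambda/3$. Then $b^\eps h/C\le h'\le h$ and $|s'-s|\le Cb/T'\le b^{-0.51}$. Also $P'\subset P$. This gives all conditions on a tube except the $L^{100}$ bound.

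If $2\lambda>h/(10L)$, then $h\le Ch'$, and that bound is inherited from $P$. Otherwise let $Z^\sharp\supset Z'$ be the cell over $I'\times LJ'$. We claim that $P'\subset\co Z^\sharp$. Then Lemma~\ref{le:tube}(ii) gives $\|f-c'\|_{L^{100}(P')}\le Ch'$, as required.

Suppose that at some time $t_1\in\frac12I'$ the slice of $Z^\sharp$ ends within $20b'$ of $\gamma'(t_1)$, say on the right. Let $\Omega_+$ be the component of $(I'\times\R)\setminus Z'$ which contains all large $y$. Take $f_{Z^\sharp}$ on $\Omega_+$ and extend it by its constant boundary value. The resulting function passes from an endpoint of $\frac13J'$ to an endpoint of $LJ'$. So there are at least $L/5$ disjoint intervals of half-length $2\lambda$ in $LJ'$, each with a front in $\Omega_+\cap Z^\sharp$. At time $t_1$ all these fronts lie in an interval of length $21b'$. One of them therefore has a slice of measure at most $\beta$. Thus $2\lambda$ is admissible, a contradiction.
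\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:cacc}]
After a shear and the subtraction of an affine function we may assume that $\gamma=0$, $c=0$, and $L=0$ in \eqref{eq:height}. Take $I'$ and a tube as in Lemma~\ref{le:child}. Denote its excess by $\cG'$ and its optimal constant by $\bar q'$. The $L^{100}$ bound and H\"older's inequality give
\begin{equation}\label{eq:error}
(b/T')^2\avg_{I'\times(-20b,20b)}(h^2+f^2)\le b^{0.9}.
\end{equation}

In the coordinates $(t,y')$ with $y'=y-\gamma'(t)$, the derivatives of $v$, up to an affine function, are $\hat f:=f-c'$ and $\hat q:=q+s'\hat f-\bar q'$. Let $\eta(t)$ be a cutoff function supported in $\frac14I'$ with $\eta=1$ on $\frac18I'$. Put
\[
G(y'):=\frac1{T'}\int\eta^2\hat q^2\,dt,\qquad |y'|\le10b .
\]
Test \eqref{eq:quadratic} with $\eta^2(t)\chi(y')$, where $\chi$ is a Green function of $(-10b,10b)$. By \eqref{eq:error} and \eqref{eq:H2}, $G$ differs from an affine function by at most $Cb^{0.45}\sup G^{1/2}+Cb^{0.9}$. Moreover $G\ge0$, and $G\le C\cG'$ at some point with $|y'|<b'$. Hence
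\[
\sup G\le C\cG'+Cb^{0.9}.
\]
Since $|s'|\le Cb/T'$, \eqref{eq:error} now implies
\[
\avg_{\frac18I'\times(-b,b)}(q-\bar q')^2\le C\cG'+Cb^{0.9}.
\]

To bound $\bar q'$, let $\varphi$ be a bump on $\frac18I'$ with mean $1$. By \eqref{eq:height} and \eqref{eq:error}, $|\avg(\varphi q)|=|\avg(\varphi'v)|\le Cb^{0.45}$ on the same rectangle. So $\bar q'^2\le C\cG'+Cb^{0.9}$. We cover $\frac14I$ by intervals $\frac18I'$ with bounded overlap. For the supremum $\cG(b)$ of the excess over all tubes of width $b$ we obtain
\begin{equation}\label{eq:rec}
\cG(b)\le C\,\cG(b^{1+\eps})+Cb^{0.9}.
\end{equation}

Finally we use H\"older continuity, with constants $C_v$ that may depend on $v$. A front in a tube satisfies $h\le C_vb^{\alpha}$. Hence $T\le C_vb^{0.9}$, and $P$ has diameter at most $C_vb^{0.38}$. Also the average of $s^2(f-c)^2$ over $P$ is at most $b^{-1.11}h^2\le C_vb^{0.09}$. Thus $\cG(b)\le C_vb^{0.09}$. The widths $b^{(1+\eps)^k}$ decay faster than any exponential, so the remainder disappears when we iterate \eqref{eq:rec}. This gives $\cG(b)\le Cb^{0.9}$.
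\end{proof}

\section{Blow-up and proof of the chain rule}\label{se:blowup}
\begin{proof}[Proof of Theorem~\ref{th:chain}]
Suppose that the theorem is false. Then there are $\sigma_j\to0$ and functions $v_j$ with cells $U_j$ as in Proposition~\ref{pr:select}. We pass to subsequences freely, and we assume that $\varpi_j\to\varpi>0$. In this proof constants may depend on the limiting objects, but not on $j$.

\medskip
{\it Step 1}: Limit densities.\\
Let $Y_j\subset U_j$ be pieces over a fixed box $W\subset\subset Q$. Let $m$ be a weak limit on $W$ of the images of Lebesgue measure on $Y_j$ under $F_j$. Then
\begin{equation}\label{eq:const}
\Pi_j[\zeta(F_j)1_{Y_j}]\to\varpi\int\zeta\,dm\qquad\text{for }\zeta\in C_c^\infty(W).
\end{equation}
Indeed, \eqref{eq:H3} gives this for the bilinear interpolants of $\zeta$, and \eqref{eq:H1} controls the interpolation error. By \eqref{eq:B} and \eqref{eq:H2},
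\[
m_{tt}=\varpi m_{ccc}.
\]
This equation is semi-elliptic, hence hypoelliptic \cite[Section 11.1]{Hormander}, so $m$ is smooth. By scaling, $|\partial_cm|\le Cr^{-1}\sup|m|$ at the centre of a box with half-lengths $r^{3/2}$ and $r$. Iterating $k$ times with $r\sim1/k$ gives $|\partial_c^km|\le C(Ck)^k$ locally. Hence
\begin{equation}\label{eq:analytic}
m(t,\cdot)\text{ is analytic for every }t .
\end{equation}
By the equicontinuity noted after \eqref{eq:affine}, the distributions of $f_j$ on the slices of $Y_j$ converge to $m(t,\cdot)$ for every $t$. We call $m$ the density of $Y_j$.

\medskip
{\it Step 2}: A cell without high values in its hull.\\
Since $\int\zeta_{U_j}\ge1/512$, the density of $U_j$ is positive on some box $I_1\times J_1$, $J_1=(c_1,c_2)$. We arrange that $I_1\times3J_1\subset\subset Q$, and that $I_1$ is so short that $\delta\le1/4$ for this box. By the second estimate in \eqref{eq:H3}, cells of small area carry little mass. So there are cells $V_j\subset U_j$ over $I_1\times J_1$ with nonzero density. By Lemma~\ref{le:tube} the slices of $\co V_j$ have bounded length, and $f_j$ is bounded in $L^p(\co V_j)$ for each $p<\infty$.

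We claim that for $t_1\in I_1$ and $c_2<c'<1$,
\begin{equation}\label{eq:nohigh}
|\{y\in\co(V_j)_{t_1}:\ f_{U_j}>c'\}|\to0 .
\end{equation}
By Lemma~\ref{le:top}(iii) these points are adjacent to leaves of $\{f_{U_j}>c_2\}$ in $\co V_j$. Let $D_j$ be the union of those in $\{t>t_1\}$; the others are treated in the same way. Take $\Psi=0$ below $c_2$ with $0\le\Psi'''\in C_c^\infty(c_2,c')$, $\Psi'''\neq0$. Above $c'$, $\Psi$ is a quadratic polynomial with positive minimum on $\R$. We use this polynomial of $f_j$ where $f_{U_j}=1$. The identity which led to \eqref{eq:leaf} then bounds the measure in question by
\[
-C\,\Pi_j[(t-t_1)\Psi'''(f_j)1_{D_j\cap U_j}]+o(1),
\]
where we used \eqref{eq:H2}. By \eqref{eq:const}, with \eqref{eq:H1} for a thin layer near $t=t_1$, the flux term has a nonnegative limit. Here we use that $\varpi>0$. This proves \eqref{eq:nohigh}.

Combining \eqref{eq:nohigh} with \eqref{eq:analytic}, we obtain the following principle.
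\begin{itemize}
\item[(X)] Let $I'\subset\subset I_1$, $t_1\in I'$ and $-1<c'<c''$. Let $O_j$ be a union of components of $\{t\in I',\,f_{U_j}>c'\}$ whose slice at time $t_1$ lies in $\co V_j$. Then $|\{y\in(O_j)_{t_1}:f_{U_j}>c''\}|\to0$.
\end{itemize}
Indeed, for $\max(c',c_2)<c_3<1$ the set $O_j\cap\{f_{U_j}<c_3\}$ is a piece. At time $t_1$ its density vanishes above $c_2$, and hence identically.

\medskip
{\it Step 3}: A monotone profile.\\
Choose $t_0$ at which the density of $V_j$ does not vanish identically, and translate in $y$ so that $(V_j)_{t_0}$ is bounded. The images of Lebesgue measure on $(V_j)_{t_0}$ under $y\mapsto(y,f_j)$ converge to a nonzero measure on $\R\times J_1$ whose marginals have no atoms. Its support therefore contains points $(y_i,a_i)$ with $y_1<y_2<y_3<y_4$ and $a_i$ strictly monotone. Replacing $v_j$ by $-v_j(t,-y)$ if necessary, we may assume that $a_i$ increases. Let $\eta>0$ be small compared with all differences of the $y_i$ and of the $a_i$.

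By Lemma~\ref{le:leaf}, arbitrarily near each point of the support there pass barriers in $V_j$ which meet $\{t=t_0\}$ once and on which $f_j$ is almost constant. Their time interval is short but independent of $j$. We apply this to two points of the support very close to $(y_4,a_4)$, with different positions and levels. Between the two barriers there is a front. By Lemma~\ref{le:tube}(i), on a shorter time interval it contains a front which lies in a very narrow strip. We shear along this strip, which \eqref{eq:H2} permits.

In this way we find an interval $I\ni t_0$ and barriers $\gamma_j^-,\gamma_j^+\subset V_j$ for $I$ with the following properties. The barrier $\gamma_j^+$ lies in $\{|y-y_4|<\eta\}$, and $f_j>a_3$ on it. The barrier $\gamma_j^-$ meets $\{t=t_0\}$ once, near $y_1$, and $f_j<a_1+\eta$ on it. In particular $\co V_j$ is bounded over $I$.

Let $\check f_j$ be $\max(f_{U_j},a_1+\eta)$ on the right side of $\gamma^-_j$, and $a_1+\eta$ elsewhere. This is a profile, and (X) has the following consequence.
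\begin{itemize}
\item[(P)] Let $\gamma_j$ be barriers for $I'\subset I$ on which $\check f_j<c'$, and let $t_1\in I'$. Suppose that their points at time $t_1$ lie in $\co V_j$. Then for $c''>c'$ the measure of the set of $y$ on the left side of $\gamma_j$ with $\check f_j(t_1,y)>c''$ tends to zero.
\end{itemize}
To see this, apply (X) to the part of $\{\check f_j>c'\}$ on the left side of $\gamma_j$. It lies on the right side of $\gamma_j^-$, so its slice lies in $\co V_j$.

It follows that at each time $t_1\in I$ the functions $\check f_j$ are asymptotically nondecreasing on $\co(V_j)_{t_1}$. Indeed, suppose that a set of measure bounded below with high values lies to the left of such a set with lower values. Lemma~\ref{le:leaf} provides a low barrier which meets $\{t=t_1\}$ only in one point of the second set. This contradicts (P).

Let $\tilde f_j$ be $\min(\check f_j,a_3)$ on the left side of $\gamma_j^+$, and $a_3$ elsewhere. This is a crossing profile with transition set in $\co V_j$. For each step $\Theta$ the functions $\Gamma_{j,\Theta}$ converge locally uniformly. For a step with transition in $(a_3-\eta,a_3)$, the limit at $t_0$ is at most $y_3$, by monotonicity. After shrinking $I$ it is less than $y_4-2\eta$ on $I$. By monotonicity again, the limit of $\check f_j$ exceeds $a_3-\eta$ on the part of the hull with $y>y_4-\eta$.

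We now truncate $\tilde f_j$ to $J:=(a_1+\eta,a_3-\eta)$ and keep its name. Then $\tilde f_j(t,\cdot)$ converges in measure to a nondecreasing function for every $t\in I$. The inverse $\Gamma(t,\cdot)$ of the limit satisfies $\partial_c\Gamma=m$, where $m$ is the density of the transition sets $Y_j$. By \eqref{eq:B} and \eqref{eq:const},
\[
\frac{d^2}{dt^2}\int\Theta'\,\Gamma\,dc=\varpi\int\Theta'''m\,dc .
\]
So $\Gamma$ is smooth. Because of the point $(y_2,a_2)$, $m$ does not vanish identically.

Choose a small rectangle $R$ around a point $(t,\Gamma(t,c))$ with $m(t,c)>0$. It lies in $\co V_j$ for large $j$, since $\Gamma_{j,\Theta}(t)\in\co(Y_j)_t$ for all steps. On $R$ we have $|R\setminus Y_j|\to0$, and
\begin{equation}\label{eq:fconv}
f_j\to f_\infty\ \text{ in $L^p(R)$ for all }p<\infty,\qquad f_\infty\text{ smooth},\qquad\partial_yf_\infty>0 .
\end{equation}

\medskip
{\it Step 4}: Compactness of $q_j$.\\
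Let $(t_1,y_*)\in R'\subset\subset R$ and $c:=f_\infty(t_1,y_*)$. For small $h$ and a large constant $C_3$ put $b:=C_3h$ and $T:=h^{3/2}b^{3\eps}$. Let $I'$ be the interval with centre $t_1$ and half-length $T$. We claim that for large $j$ there is a tube of width $b$ with $\gamma\equiv y_*$ over $I'\times(c-h,c+h)$.

The number $\delta(T,h)$ is small. So Lemma~\ref{le:leaf} provides barriers for $I'$ with $\tilde f_j<c-3h$ and $\tilde f_j>c+3h$, respectively, which meet $\{t=t_1\}$ once, within $Ch$ of $y_*$. Between them there is a front. By Lemma~\ref{le:tube}(i) it contains a front $Z_j$ over $I'\times(c-h,c+h)$ which lies in a strip $\{|y-\gamma_j(t)|<Ch\}$, with $|\gamma_j(t_1)-y_*|\le Ch$.

Apply (P) to barriers in $Z_j$ at the two times $t_1\pm T/2$. This shows that $\gamma_j\le y_*+Ch$ at both times. Since $\gamma_j$ is affine, $|\gamma_j-y_*|\le Ch$ on $I'$. So $Z_j\subset\{|y-y_*|<b\}$ if $C_3$ is large. The $L^{100}$ bound follows from \eqref{eq:fconv}, and the claim is proved.

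By Proposition~\ref{pr:cacc} the mean square oscillation of $q_j$ on $\frac14I'\times(y_*-b,y_*+b)$ is at most $Cb^{0.9}$ for large $j$. Such rectangles cover $R'$ with bounded overlap, and $h$ is arbitrary. Hence $q_j$, minus a constant, is precompact in $L^2(R')$. After subtracting affine functions of $t$, we have $v_j\to v_\infty$ strongly in $W^{1,2}(R')$.

By \eqref{eq:quadratic} and \eqref{eq:H2}, $v_\infty$ satisfies \eqref{eq:quadratic} with $E=0$. Since $f_\infty$ is smooth, $\partial_tv_\infty$ is smooth up to a function of $t$, and the equation reads $\partial_t^2v_\infty\,\partial_yf_\infty=(\partial_tf_\infty)^2$. As $\partial_yf_\infty>0$, it follows that $v_\infty$ is smooth and $\det D^2v_\infty=0$.

\medskip
{\it Step 5}: Conclusion.\\
Apply the claim of Step 4 at two points of $R'$ with the same $t_1$ and with small $h$. We obtain barriers for a common interval $I''$, confined to two narrow strips in $R'$. Choose $\Psi$ vanishing for low values, with $0\le\Psi'''\not\equiv0$ supported strictly between the values of $f_\infty$ on the two strips. Let $\xi=\varphi(t)\chi(y)\in C_c^\infty(R')$, with $0\le\varphi\in C_c^\infty(I'')$, $\varphi\ne0$, and $\chi=1$ on an interval containing both strips.

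We use \eqref{eq:master} with zero on the left side of the first barrier and with $\Psi$ between the barriers. On the right side of the second we use the quadratic polynomial which $\Psi$ equals for high values. The last term of \eqref{eq:master} then takes the form $-\frac12\int\xi_{yy}\Psi''q^2$. By Step 4 and \eqref{eq:fconv} the right hand side converges to
\[
\int\xi\,\Psi''(f_\infty)\det D^2v_\infty\,dx=0 .
\]
On the left hand side the term with $E_j$ tends to zero. The cells between the barriers which are not in $U_j$ have vanishing area, so by \eqref{eq:H1} they do not contribute. By \eqref{eq:const} the left hand side therefore converges to $\varpi\int\xi\,\Psi'''(f_\infty)\,dx>0$. This is a contradiction.
\end{proof}

\section{Proof of the main result}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\alpha_0\geq3/5$ be as in Theorem~\ref{th:chain}. We may assume that $\alpha<2/3$.

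\medskip
{\it Step 1}: The Gauss equation.\\
Let $u_r$ be mollifications of $u$ in a chart, with normals $N_r$. Since $\alpha>1/2$, the metrics induced by $u_r$ converge to $g$ in $C^1$, by the commutator estimate of \cite{CDS}. Their curvature forms are exterior derivatives of connection forms, which converge uniformly. Hence $\int\xi\,N_r^*\vol_{S^2}\to\int\xi K\,d\vol_M$ for $\xi\in C^1_c$.

Locally, after a rotation, the surface is the graph of a function $v\in C^{1,\alpha}$. By the invariance of \eqref{eq:J} we obtain, for $w=\nabla v$,
\[
\cJ_{\phi_0}=K\sqrt{1+|w|^2},\qquad\phi_0(p):=(1+|p|^2)^{-3/2}.
\]
By Lemma~\ref{le:flux}, Theorem~\ref{th:chain} applies. Thus $\cJ_\phi=\phi(w)E$ with $E=K(1+|w|^2)^2$.

In invariant terms, $N_k^*(\phi\,\vol_{S^2})\to\phi(N)K\vol_M$ in distributions, whenever $C^1$ maps $N_k$ converge to $N$ in $C^\beta$ with $\beta>1/2$. For $\phi$ as in (i), test with a cutoff function in $V$ which equals $1$ near $V\cap N^{-1}(\mathrm{supp}\,\phi)$. The degree formula for $N_k$ then gives (i).

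\medskip
{\it Step 2}: Nonnegative curvature.\\
Following \cite{LP}, consider $w^\lambda:=w+\lambda x^\perp$ in a graph patch. For smooth $v$ we have $\det\nabla w^\lambda=\det D^2v+\lambda^2$. Hence $w^\lambda$ has Jacobian $E+\lambda^2>0$ and vanishing flux. By Lemma~\ref{le:flux} it satisfies the chain rule and therefore the degree formula. So its degree on $V$ is at least $1$ at every point of $w^\lambda(V)\setminus w^\lambda(\partial V)$. Letting $\lambda\to0$, we get the same for $w$.

If $V$ is the interior of a finite union of squares, then $|w(\partial V)|=0$, because $\alpha>1/2$. Thus (i) gives $|N(V)|\le\int_VK\,d\vol_M$. Exhaustion of open sets and outer approximation yield (ii).

\medskip
{\it Step 3}: Closed surfaces.\\
Let $M_+$ be the closed set of points whose tangent plane supports $u(M)$. For each $e\in S^2$ it contains two points with normal in $\{e,-e\}$. Applying (ii) to fine partitions of $M_+$, we find
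\[
4\pi\le\int_{S^2}\#\big(M_+\cap N^{-1}(e)\big)\,d\vol_{S^2}(e)\le\int_{M_+}K\,d\vol_M .
\]
Since $K>0$ and $\int_MK\,d\vol_M=4\pi$, we have $M_+=M$. So $u$ maps $M$ to the boundary of the convex hull of $u(M)$. By invariance of domain it is a covering map onto this sphere, hence a homeomorphism. Isometric closed convex surfaces are congruent, by Pogorelov's theorem \cite[Chapter III]{Pogorelov}. This proves (iii).

\medskip
{\it Step 4}: Flat surfaces.\\
If $K=0$, then $|N(M)|=0$ by (ii). A $C^1$ surface whose spherical image has measure zero is developable in the sense of (iv), see \cite[Chapter IX]{Pogorelov} and \cite{Korobkov}.
\end{proof}

\end{document}
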